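\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Robust Team Incentives without Complementarities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A principal offers private success bonuses to a team and wants effort to be the only equilibrium. Her least cost is known when efforts are complements. We determine it for every strictly increasing technology. Optimal bonuses solve a convex program with one constraint per coalition. They are approached by a finite scheme in which each agent sees his own counter in a random countdown and receives a high bonus only in the rare event that it shows zero. The scheme does not rely on iterated dominance, which can be more expensive by an unbounded factor. Uniqueness is free exactly when every coalition contributes at least the sum of its members' marginal contributions. We also characterize implementability and least cost when agents have many actions.
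\end{abstract}

\section{Introduction}

When a team is paid for joint success, the return to one member's effort depends on what the others do. A bonus that sustains effort among agents who trust one another may also sustain shirking among agents who do not. A principal who cannot choose the equilibrium must therefore pay to remove the bad ones. How much she pays depends on the technology and on what each agent knows about the others' contracts.

This problem is well understood when efforts are complements. Winter (2004) shows that with public contracts the principal ranks the agents and pays each enough to work once those ranked ahead of him do. Halac, Lipnowski, and Rappoport (2021) solve the problem with private contracts, where she gains by leaving agents unsure of their ranks. Both solutions use supermodularity of the success function, which makes a unique equilibrium the outcome of iterated dominance.

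Many technologies are not supermodular. Returns to effort may rise until a team reaches a critical size and fall afterward. A project may need several tasks, each of which several people can perform. An agent's effort then encourages some coworkers and discourages others, there need be no smallest equilibrium, and a unique equilibrium need not come from any ranking. Two questions arise. What is the least cost of unique implementation for a general technology, and what kind of scheme achieves it?

We answer both in the model of Halac, Lipnowski, and Rappoport (2021), with supermodularity removed and no assumption put in its place. Agent $i$ works at cost $c_i$, and the project succeeds with probability $P(J)$ when the set $J\subseteq N$ works. The principal commits to a joint distribution of private messages and bonuses. Work must be the unique Bayesian Nash equilibrium.

Two benchmarks bracket her cost. The first asks only that work be an equilibrium. The second extends the ranking logic to general technologies: each agent must want to work whatever the agents behind him do. For example, let three agents have unit costs, and let the success probability be $0$, $0.1$, $0.7$, or $1$ when zero, one, two, or three of them work. Bonuses totaling $10$ make work an equilibrium, but they leave universal shirking as a strict equilibrium. The best ranking scheme costs $90/7\approx12.9$. We show that the least cost of unique implementation is $10$.

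Our main result, Theorem \ref{thm:main}, gives the general answer. The optimal bonuses minimize $\sum_i b_i$ subject to
\[
\sum_{i\in S}\frac{c_i}{b_i}\le P(N)-P(N\setminus S)\qquad\text{for every coalition }S.
\]
These constraints are necessary because the maximizer of a weighted surplus is always an equilibrium. The difficulty is sufficiency, since the surplus may have many local maxima and the game many mixed equilibria. We remove all of them with one information structure, which does not depend on the technology or the costs.

The principal simulates independent countdowns, one per agent, from a common random starting value. She shows each agent his own counter at a random instant. The rare agent who sees zero receives a bonus that makes work dominant. In any equilibrium, no agent gains by acting as though his counter were one lower. Summed over agents, these inequalities telescope along the countdown. They imply that the weighted surplus is on average at least as high at the start as at the end, when everyone works. As work uniquely maximizes that surplus, every type must work.

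The characterization has several implications. Uniqueness costs nothing extra if and only if every coalition's contribution is at least the sum of its members' marginal contributions (Proposition \ref{prop:free}). For identical agents and an S-shaped technology, this says that marginal product is at most average product (Proposition \ref{prop:identical}). Ranking schemes can cost up to $n/2$ times the optimum in a team of $n$ agents, and the loss from requiring dominance solvability is also unbounded (Proposition \ref{prop:gap}).

Finally, we consider three extensions. The first allows many actions, an arbitrary success function, and an arbitrary target profile. The target action may then be dominant at no bonus. Theorem \ref{thm:many} gives a necessary and sufficient condition for implementing the target with probability approaching one, together with the least cost. The second treats contractible participation, where mixed externalities can make private offers strictly better than public ones. The third shows that the scheme survives extrinsic correlation and needs no message other than the bonus.

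\emph{Outline.} Section \ref{sec:model} sets up the model, and Section \ref{sec:bench} solves the benchmarks. Section \ref{sec:optimal} derives the optimal scheme. Section \ref{sec:implications} draws out its implications, and Section \ref{sec:extensions} contains the extensions. Proofs are collected in the Appendix.

\paragraph{Literature review.}
The paper belongs to the literature on unique implementation that follows Segal (2003) and Winter (2004), surveyed by Halac (2025). The closest papers are Halac, Lipnowski, and Rappoport (2021) and Morris, Oyama, and Takahashi (2022). The latter use their theory of binary-action supermodular games (Morris, Oyama, and Takahashi, 2024) to express the supermodular solution through a potential and the core of $P$. The convex program above is thus theirs in the supermodular case. Our contribution is to prove that it gives the least cost for every technology, which to our knowledge was not known, and to extend the solution to many actions.

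Halac, Lipnowski, and Rappoport (2022) study general binary decisions and require a unique rationalizable outcome. Recent work such as Ichihashi, Li, and Zou (2026) also uses rationalizability. Our ranking benchmark specializes the approach of the former paper, and Proposition \ref{prop:gap} shows that it can be far from optimal under unique equilibrium. Bernstein and Winter (2012) consider mixed externalities with public offers. Babaioff, Feldman, Nisan, and Winter (2012) study general team technologies when the principal selects the equilibrium.

Our lower bound uses the potentials of Monderer and Shapley (1996) in the manner of Ui (2001): a maximizer of the expected potential is a Bayesian equilibrium. Ui concludes that \emph{some} equilibrium stays near the potential maximizer when committed types are rare. Hoshino and Ui (2026) show that this conclusion fails for general payoff perturbations. Random bonuses preserve the potential, and we design a perturbation in which \emph{every} equilibrium plays its maximizer.

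The upper bound draws on three earlier ideas. Contagion from rare types goes back to Rubinstein (1989). Shifting a strategy profile along the signal line to compare potentials appears in Frankel, Morris, and Pauzner (2003) and, in coding theory, in Yedla, Jian, Nguyen, and Pfister (2014), in both cases for monotone systems. Summing incentive constraints along Markov deviations is the method of Hart and Schmeidler (1989) and Myerson (1997). The countdown prior makes such a sum telescope exactly, so that monotonicity is not needed.

\section{Model}\label{sec:model}

\paragraph{Setup.}
A principal (she) contracts with agents $N=\{1,\dots,n\}$, where $n\ge2$. All parties are risk neutral. Agent $i$ (he) privately chooses to work at cost $c_i>0$ or to shirk. If $J$ is the set of agents who work, the project succeeds with probability $P(J)\in[0,1]$. We assume only that $P$ is strictly increasing with respect to inclusion. Write
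\[
\Delta_i(J):=P(J\cup\{i\})-P(J),\qquad L(S):=P(N)-P(N\setminus S)
\]
for the \emph{marginal contribution} of $i\notin J$ and the \emph{loss} when coalition $S$ shirks. Let $L_i:=L(\{i\})$.

\paragraph{Incentive scheme.}
Only success is contractible, and agents have limited liability. A \emph{scheme} $s=(T,q,B)$ consists of finite type sets $T_i$, a prior $q$ on $T=\prod_iT_i$ under which every type has positive probability, and bonuses $B_i:T_i\to\mathbb R_+$ paid upon success.

\paragraph{Timing and payoffs.}
The principal announces $s$. A profile $t$ is drawn from $q$, and agent $i$ learns $t_i$. The agents then act simultaneously, and agent $i$'s expected payoff given $J$ is $B_i(t_i)P(J)-c_i\one\{i\in J\}$. An \emph{equilibrium} is a Bayesian Nash equilibrium, pure or mixed.

\paragraph{Robustness.}
A scheme \emph{uniquely implements work} if its only equilibrium has every type working. The expected payment is then $P(N)W(s)$, where $W(s):=\sum_i\E[B_i(t_i)]$. We call $W(s)$ the cost of the scheme.

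\begin{definition}\label{def:cost}
The \emph{least cost} $W^*$ is the infimum of $W(s)$ over schemes that uniquely implement work. A sequence of such schemes is \emph{optimal} if its costs converge to $W^*$.\footnote{Halac, Lipnowski, and Rappoport (2021) ask for uniqueness after all bonuses are raised by any $\varepsilon>0$. The infimum is the same. Their schemes satisfy our definition after such a raise, and the schemes of Theorem \ref{thm:main} satisfy theirs.}
\end{definition}

\section{Benchmarks}\label{sec:bench}

The \emph{partial-implementation cost} $W^P$ is the least cost of making work one of the equilibria. The second benchmark requires some notation.

\paragraph{Secured contribution.}
If agent $i$ knows only that the agents in $J$ work, his marginal contribution is at least
\[
\delta_i(J):=\min_{J\subseteq K\subseteq N\setminus\{i\}}\Delta_i(K).
\]
This function is positive and nondecreasing in $J$. Fix throughout a bonus $\overline b_i>c_i/\delta_i(\emptyset)$. It makes work strictly dominant for agent $i$.

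\paragraph{Ranking schemes.}
Given a scheme, let $Z^0=\emptyset$, and let $Z^{r+1}$ be the set of types $t_i$ such that
\begin{equation}\label{eq:secured}
B_i(t_i)\,\E\big[\delta_i(\{j\ne i:t_j\in Z^r\})\mid t_i\big]>c_i .
\end{equation}
These sets grow with $r$. We call $s$ a \emph{ranking scheme} if they eventually contain every type. Equivalently, work is the only interim correlated rationalizable action of every type (Dekel, Fudenberg, and Morris, 2007). Let $W^R$ be the infimum cost of ranking schemes. Clearly $W^P\le W^*\le W^R$.

\begin{proposition}\label{prop:bench}
The benchmark costs are
\[
W^P=\sum_i\frac{c_i}{L_i},\qquad
W^R=\min_\rho\sum_i\frac{c_i}{\E_\rho[\delta_i(\Gamma_i)]},
\]
where $\rho$ ranges over distributions on orderings of $N$ and $\Gamma_i$ is the set of agents ahead of $i$.
\end{proposition}

The second formula follows Halac, Lipnowski, and Rappoport (2021, 2022); we include a proof for completeness. If $P$ is supermodular, then $\delta_i=\Delta_i$ and the formula is their solution for $W^*$. If $P$ is submodular, then $\delta_i\equiv L_i$ and all three costs coincide. Between these cases, (\ref{eq:secured}) insures each agent against his own worst conjecture. Different agents fear different things, so these conjectures may be mutually inconsistent. The principal may then be paying to rule out behavior that is not an equilibrium.

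\section{Optimal Incentive Scheme}\label{sec:optimal}

Section \ref{sec:aux} derives constraints that every uniquely implementing scheme satisfies. Section \ref{sec:main} shows that they are the only constraints the principal faces.

\subsection{An Auxiliary Problem}\label{sec:aux}

An agent with bonus $b_i$ is willing to work if he expects a marginal contribution of at least $x_i=c_i/b_i$, which we call his \emph{threshold}. With fixed bonuses, every agent acts as if to maximize the \emph{weighted surplus} $P(J)-\sum_{i\in J}x_i$. Any maximizer of this surplus is an equilibrium. Unique implementation therefore requires the \emph{coalition constraints}
\begin{equation}\label{eq:CC}
\sum_{i\in S}x_i\le L(S)\qquad\text{for all }S\subseteq N. \tag{CC}
\end{equation}
Under a random scheme, the same constraints apply to expected thresholds.

\begin{proposition}\label{prop:aux}
If $s$ uniquely implements work, then $x_i:=\E[c_i/B_i(t_i)]$ satisfies (\ref{eq:CC}), and $\E[B_i(t_i)]\ge c_i/x_i$. Hence $W^*$ is at least the value of
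\begin{equation}\label{eq:aux}
\min_{x\in(0,\infty)^n}\ \sum_i\frac{c_i}{x_i}\qquad\text{s.t. (\ref{eq:CC})}.
\end{equation}
\end{proposition}

The feasible set of (\ref{eq:aux}) is nonempty, bounded, and convex. The objective is strictly convex and diverges as any $x_i\to0$. There is thus a unique solution $x^*$. Let $b_i^*:=c_i/x_i^*$.

\subsection{Main Result}\label{sec:main}

Fix an integer $m\ge1$ and consider the following process. A number $\theta$ is drawn uniformly from $\{1,\dots,m\}$, and $n$ counters start at $\theta$. Each counter falls by one at the arrivals of its own independent rate-one Poisson process until it reaches zero. Let $\tau$ be the time at which the last counter reaches zero. The \emph{countdown prior} on $\{0,\dots,m\}^n$ is
\[
q_m(t):=\frac{\E[\text{time before $\tau$ during which the counters read }t]}{\E[\tau]} .
\]
The \emph{countdown scheme} with bonuses $b$ draws types from $q_m$. It offers agent $i$ the bonus $\overline b_i$ if $t_i=0$ and $b_i$ otherwise.

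\begin{theorem}\label{thm:main}
For every strictly increasing $P$, the least cost is $W^*=\sum_ib_i^*$. Moreover:
\begin{enumerate}
\item[(i)] If $b_i>b_i^*$ for all $i$, then for every $m$ the countdown scheme with bonuses $b$ uniquely implements work. Its cost is at most $\sum_ib_i+\sqrt{2n/(m+1)}\sum_i\overline b_i$.
\item[(ii)] Along every optimal sequence, $\E|B_i(t_i)-b_i^*|\to0$ for all $i$.
\end{enumerate}
\end{theorem}

The result rests on two properties of the prior. Let $D_it$ be the profile obtained from $t$ by replacing $t_i$ with $\max\{t_i-1,0\}$.

\begin{lemma}\label{lem:flow}
Under $q_m$, every type has positive probability, and $q_m(t_i=0)\le\sqrt{2n/(m+1)}$. For every function $F:\{0,\dots,m\}^n\to\mathbb R$,
\begin{equation}\label{eq:flow}
\sum_i\sum_tq_m(t)\big[F(D_it)-F(t)\big]
=\frac1{\E[\tau]}\Big[F(0,\dots,0)-\frac1m\sum_{k=1}^mF(k,\dots,k)\Big].
\end{equation}
\end{lemma}

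The first property keeps the high bonuses cheap. A countdown lasts for a time of order $m$, while the counters reach zero within a time of order $\sqrt m$ of one another.

The second property removes the bad equilibria. Take any equilibrium, and let $F(t)$ be the expected weighted surplus at type profile $t$. The $i$th term on the left of (\ref{eq:flow}) is proportional to agent $i$'s gain from having each positive type imitate the type just below. The left side is therefore nonpositive. On the right, $F(0,\dots,0)$ is the largest possible surplus, because types zero work. Hence $F(k,\dots,k)$ is also maximal for every $k$, so type $k$ of every agent works. The argument never asks whether one agent's effort encourages another's, and it applies to any number of actions.

\begin{lemma}\label{lem:select}
Let $A_1,\dots,A_n$ be finite sets, and let $\varphi:\prod_iA_i\to\mathbb R$ have a unique maximizer $a^*$. Suppose that types are drawn from $q_m$, that type zero of each agent $i$ plays $a_i^*$, and that all other types maximize the expectation of $\varphi$. Then in the unique equilibrium every type of each agent $i$ plays $a_i^*$.
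\end{lemma}

\section{Interpretations and Implications}\label{sec:implications}

Section \ref{sec:special} reads the solution in terms of the technology. Section \ref{sec:gap} compares it with what iterated dominance can achieve.

\subsection{Interpreting the Coalition Constraints}\label{sec:special}

\paragraph{When uniqueness is free.}
The single-agent constraints in (\ref{eq:CC}) are those of partial implementation. Uniqueness is costly exactly when the constraint of a larger coalition is not implied by them.

\begin{proposition}\label{prop:free}
We have $W^*=W^P$ if and only if $\sum_{i\in S}L_i\le L(S)$ for every $S\subseteq N$.
\end{proposition}

This is the condition that ``agents are substitutes'' from package assignment (Bikhchandani and Ostroy, 2002). It is weaker than submodularity because it concerns only departures from the full team. It can hold even when universal shirking is a strict equilibrium at the partial-implementation bonuses, as in the example of the Introduction.

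\paragraph{Identical agents.}
Suppose that $c_i=c$ and $P(J)=p(|J|)$, and let $d_k:=p(k)-p(k-1)$. Call the technology \emph{S-shaped} if $d_k$ is first nondecreasing and then nonincreasing in $k$.

\begin{proposition}\label{prop:identical}
With identical agents,
\[
b_i^*=c\,\max_{0\le k<n}\frac{n-k}{p(n)-p(k)} .
\]
If the technology is S-shaped, then $b_i^*=c/\min\{d_n,(p(n)-p(0))/n\}$. With deterministic bonuses, the infimum cost of unique implementation is $\sum_{k=1}^nc/\min_{j\ge k}d_j$.
\end{proposition}

The finding of Halac, Lipnowski, and Rappoport (2021) that identical agents receive identical bonuses thus holds for all technologies. Under an S-shaped technology, the bonus is set by the smaller of marginal and average product. A team large enough that marginal product has fallen below average product needs no premium for uniqueness. With deterministic bonuses, a premium remains whenever $d_1<d_n$. In the example of the Introduction they cost $50/3$, against $W^*=10$.

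\paragraph{Overlapping coalitions.}
For supermodular $P$, the binding coalitions are closed under unions and intersections, so they sort the agents into tiers. In general they do not. Let $n=3$, $L_i=0.45$, $L(\{1,2\})=L(\{2,3\})=0.5$, $L(\{1,3\})=0.95$, and $L(N)=1$. For nearly equal costs, only $\{1,2\}$ and $\{2,3\}$ bind, and
\[
b_3^*=2c_3\Big(1+\sqrt{c_2/(c_1+c_3)}\Big).
\]
A rise in agent 1's cost \emph{lowers} agent 3's bonus. The principal reassures agent 1 by paying agent 2 more, and this reassures agent 3 as well.

\subsection{The Cost of Iterated Dominance}\label{sec:gap}

Let $W^D$ be the infimum cost of schemes in whose strategic form only ``always work'' survives iterated deletion of strictly dominated strategies. Each step of (\ref{eq:secured}) is such a deletion, so $W^*\le W^D\le W^R$.

\begin{proposition}\label{prop:gap}
For every technology, $W^R\le\frac n2W^*$, and the factor $\frac n2$ cannot be improved. If $n$ is a perfect square, the supremum of $W^D/W^*$ over technologies and costs is at least $\sqrt n/2$.
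\end{proposition}

Ranking schemes are therefore optimal for two agents, but not for three or more in general. The second statement shows that no construction based on iterated dominance could prove Theorem \ref{thm:main}, even up to a constant factor. The example behind it is a matrix organization, in which agents who share a row or a column are complements and all other pairs are substitutes.

\section{Extensions}\label{sec:extensions}

\subsection{Many Actions}\label{sec:many}

Let agent $i$ choose from a finite set $A_i$ at cost $c_i(a_i)\ge0$, where distinct actions have distinct costs. The success function $P:A\to[0,1]$ on $A=\prod_iA_i$ is now arbitrary. Schemes are as before. The principal targets a profile $a^*$ with $P(a^*)>0$. Because a high bonus may push an agent past his target, we let her miss it with vanishing probability.

\begin{definition}
A sequence of schemes \emph{implements} $a^*$ if the smallest equilibrium probability of $a^*$ tends to one. Its cost is the limit inferior of the largest equilibrium expected payment, divided by $P(a^*)$. Let $W^*(a^*)$ be the infimum of these costs, with $\inf\emptyset=\infty$.
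\end{definition}

Let $a_i^0$ be agent $i$'s cheapest action, which is strictly dominant at a zero bonus. Set $A_i^0=\{a_i^0\}$. Obtain $A_i^{k+1}$ from $A_i^k$ by adding every action that is agent $i$'s unique best reply at some bonus to some belief on $\prod_{j\ne i}A_j^k$. Call a profile \emph{reachable} if each of its actions lies in $A_i^\infty:=\bigcup_kA_i^k$.

Let $I:=\{i:a_i^*\ne a_i^0\}$, and suppose that $I\ne\emptyset$, since otherwise zero bonuses suffice. Let $Y$ be the set of $y\in(0,\infty)^I$ such that
\begin{equation}\label{eq:CCmany}
\sum_{i\in I}y_i\big[c_i(a_i^*)-c_i(a_i)\big]\le P(a^*)-P(a)
\quad\text{for all $a\in A$ with $a_j=a_j^0$ for $j\notin I$}. \tag{CC$'$}
\end{equation}

\begin{theorem}\label{thm:many}
The cost $W^*(a^*)$ is finite if and only if $a^*$ is reachable and $Y\ne\emptyset$. In that case,
\[
W^*(a^*)=\min_{y\in Y}\sum_{i\in I}\frac1{y_i},
\]
and this cost is approached by schemes that each have a unique equilibrium.
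\end{theorem}

Reachability is automatic in the main model, but not here. A costly technique that is useless unless two agents adopt it together is never reached, however productive it is. When the target is reachable, the principal replaces the dominant types of the countdown with rare \emph{anchor} types, whose behavior is forced by a chain of best replies starting from zero bonuses. Such chains are familiar from Weinstein and Yildiz (2007) and Penta (2013). The countdown then carries the target from this rare event to nearly all of the probability.

\subsection{Contractible Participation}

Suppose, as in Segal (2003), that the principal charges each agent a price $\pi_i(t_i)\in\mathbb R$ for participating. When the set $J$ of other agents participates, agent $i$ gains $V(J\cup\{i\})-V(J)-\pi_i(t_i)$ by joining. The function $V:2^N\to\mathbb R$ is arbitrary. This covers identical agents whose gain depends in any way on the number of participants. It also covers symmetric bilateral externalities of any signs, but not general asymmetric ones.

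\begin{proposition}\label{prop:segal}
The supremum of expected revenue over schemes that make full participation the unique equilibrium is
\[
\max\Big\{\sum_i\pi_i:\ \sum_{i\in S}\pi_i\le V(N)-V(N\setminus S)\text{ for all }S\subseteq N\Big\}.
\]
\end{proposition}

For supermodular $V$, public divide-and-conquer prices already approach the upper bound $V(N)-V(\emptyset)$, so privacy has no value. With mixed externalities it can have value. Let $n=3$, and let $V$ equal $0$, $1$, $7$, or $10$ according to the number of participants. Private offers approach a revenue of $9$. Public offers approach only $1+3+3=7$, by the sorting argument in the proof of Proposition \ref{prop:identical}.

\subsection{Correlation and Messages}

One may worry that an equilibrium not reached by dominance is unique only because agents randomize independently. One may also prefer a scheme that sends no messages besides the offers.

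\begin{proposition}\label{prop:corr}
Consider a countdown scheme as in Theorem \ref{thm:main}(i). All agents still work in every equilibrium if they also observe signals from a finite correlation device that is independent of their types. In addition, every sufficiently small perturbation of the bonuses uniquely implements work.
\end{proposition}

The principal can therefore give distinct types slightly different bonuses and tell each agent only his own. The independence assumption matters, however. The guarantee does not extend to agents who learn one another's offers.

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Babaioff, M., M. Feldman, N. Nisan, and E. Winter (2012). ``Combinatorial Agency.'' \emph{Journal of Economic Theory} 147, 999--1034.

Bernstein, S., and E. Winter (2012). ``Contracting with Heterogeneous Externalities.'' \emph{American Economic Journal: Microeconomics} 4(2), 50--76.

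Bikhchandani, S., and J. Ostroy (2002). ``The Package Assignment Model.'' \emph{Journal of Economic Theory} 107, 377--406.

Dekel, E., D. Fudenberg, and S. Morris (2007). ``Interim Correlated Rationalizability.'' \emph{Theoretical Economics} 2, 15--40.

Frankel, D., S. Morris, and A. Pauzner (2003). ``Equilibrium Selection in Global Games with Strategic Complementarities.'' \emph{Journal of Economic Theory} 108, 1--44.

Gan, T., and H. Li (2025). ``Robust Contracting with Career Concerns.'' arXiv:2507.22852.

Halac, M. (2025). ``Contracting for Coordination.'' \emph{Journal of the European Economic Association} 23, 815--844.

Halac, M., E. Lipnowski, and D. Rappoport (2021). ``Rank Uncertainty in Organizations.'' \emph{American Economic Review} 111, 757--786.

Halac, M., E. Lipnowski, and D. Rappoport (2022). ``Addressing Strategic Uncertainty with Incentives and Information.'' \emph{AEA Papers and Proceedings} 112, 431--437.

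Hart, S., and D. Schmeidler (1989). ``Existence of Correlated Equilibria.'' \emph{Mathematics of Operations Research} 14, 18--25.

Hoshino, T., and T. Ui (2026). ``A Unique Potential Maximizer Need Not Be Robust.'' arXiv:2612.40977.

Ichihashi, S., F. Li, and D. Zou (2026). ``Monitoring Hierarchies in Knowledge Production.'' arXiv:2609.10499.

Monderer, D., and L. Shapley (1996). ``Potential Games.'' \emph{Games and Economic Behavior} 14, 124--143.

Morris, S., D. Oyama, and S. Takahashi (2022). ``On the Joint Design of Information and Transfers.'' Working paper.

Morris, S., D. Oyama, and S. Takahashi (2024). ``Implementation via Information Design in Binary-Action Supermodular Games.'' \emph{Econometrica} 92, 775--813.

Myerson, R. (1997). ``Dual Reduction and Elementary Games.'' \emph{Games and Economic Behavior} 21, 183--202.

Penta, A. (2013). ``On the Structure of Rationalizability for Arbitrary Spaces of Uncertainty.'' \emph{Theoretical Economics} 8, 405--430.

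Rubinstein, A. (1989). ``The Electronic Mail Game: Strategic Behavior under `Almost Common Knowledge'.'' \emph{American Economic Review} 79, 385--391.

Segal, I. (2003). ``Coordination and Discrimination in Contracting with Externalities: Divide and Conquer?'' \emph{Journal of Economic Theory} 113, 147--181.

Ui, T. (2001). ``Robust Equilibria of Potential Games.'' \emph{Econometrica} 69, 1373--1380.

Weinstein, J., and M. Yildiz (2007). ``A Structure Theorem for Rationalizability with Application to Robust Predictions of Refinements.'' \emph{Econometrica} 75, 365--400.

Winter, E. (2004). ``Incentives and Discrimination.'' \emph{American Economic Review} 94, 764--773.

Yedla, A., Y.-Y. Jian, P. Nguyen, and H. Pfister (2014). ``A Simple Proof of Maxwell Saturation for Coupled Scalar Recursions.'' \emph{IEEE Transactions on Information Theory} 60, 6943--6965.

\endgroup

\appendix
\section{Appendix}

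\subsection{Proof of Proposition \ref{prop:bench}}

Work is an equilibrium if and only if $B_i(t_i)L_i\ge c_i$ for every type. This gives $W^P$.

Take a ranking scheme. At each profile $t$, order the agents by the round in which their types enter the sets $Z^r$, breaking ties by index. Let $\rho$ be the resulting distribution of orderings. If $t_i$ enters in round $r+1$, then $\Gamma_i$ contains every $j$ with $t_j\in Z^r$. As $\delta_i$ is nondecreasing, (\ref{eq:secured}) gives $c_i/B_i(t_i)<\E[\delta_i(\Gamma_i)\mid t_i]$. Taking expectations and applying Jensen's inequality yields $\E[B_i]\ge c_i/\E_\rho[\delta_i(\Gamma_i)]$.

Conversely, fix $\rho$, $m\ge n$, and $\varepsilon>0$. Draw an ordering from $\rho$ and an independent $\theta$ uniformly from $\{1,\dots,m\}$. Let $t_i$ be $\theta$ plus agent $i$'s position. A type in $\{n+1,\dots,m+1\}$ has posterior $\rho$ over orderings; offer him $c_i/\E_\rho[\delta_i(\Gamma_i)]+\varepsilon$. Offer $\overline b_i$ to the other types, which have total probability $(n-1)/m$. The agents ahead of $i$ have lower types than he does, so by induction on the type this is a ranking scheme. Let $m\to\infty$ and $\varepsilon\to0$. \qed

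\subsection{Proof of Proposition \ref{prop:aux}}

All bonuses are positive, since a type with a zero bonus shirks. For a pure strategy profile $\sigma$, let $J_\sigma(t)$ be the set of agents who work at $t$, and define
\[
\Psi(\sigma):=\E\Big[P(J_\sigma(t))-\sum_{i\in J_\sigma(t)}\frac{c_i}{B_i(t_i)}\Big].
\]
If one type $t_i$ changes his action, $\Psi$ changes by $q(t_i)/B_i(t_i)$ times the change in his interim payoff. Every maximizer of $\Psi$ is therefore an equilibrium. A maximizer exists, so it must be the profile in which all types work. Comparing it with the profile in which the agents in $S$ always shirk and the others always work gives
\[
P(N)-\sum_{i\in N}x_i\ge P(N\setminus S)-\sum_{i\notin S}x_i ,
\]
which is (\ref{eq:CC}). Jensen's inequality gives $\E[B_i]\ge1/\E[1/B_i]=c_i/x_i$. \qed

\subsection{Proof of Lemma \ref{lem:flow} and Lemma \ref{lem:select}}

We begin with Lemma \ref{lem:flow}. Each profile $(k,\dots,k)$ with $k\ge1$ is a possible starting point, and each counter may be the first to reach zero. As $n\ge2$, all types have positive probability.

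Let $\tau_i$ be the time at which counter $i$ reaches zero, so that $\tau=\max_j\tau_j$. Given $\theta$, each $\tau_j$ is a sum of $\theta$ independent unit exponentials and has mean and variance $\theta$. Hence
\[
\E[\tau-\tau_i\mid\theta]=\E\big[\max_j(\tau_j-\theta)\mid\theta\big]
\le\Big(\sum_j\E[(\tau_j-\theta)^2\mid\theta]\Big)^{1/2}=\sqrt{n\theta}.
\]
Since $\E[\tau]\ge\E[\theta]=(m+1)/2$, we obtain
\[
q_m(t_i=0)=\frac{\E[\tau-\tau_i]}{\E[\tau]}\le\frac{\sqrt{n\E[\theta]}}{\E[\theta]}=\sqrt{\frac{2n}{m+1}} .
\]

To prove (\ref{eq:flow}), take a profile $t$ with $z\ge1$ positive coordinates. The process visits $t$ at most once, with some probability $v$. Upon a visit it stays for an expected time $1/z$, and it leaves through each positive coordinate with probability $1/z$. Thus, for each $i$ with $t_i>0$, the probability that the process makes the move from $t$ to $D_it$ is $v/z=\E[\tau]q_m(t)$. Terms with $t_i=0$ vanish in (\ref{eq:flow}). So $\E[\tau]$ times the left side of (\ref{eq:flow}) is the expected sum of the increments of $F$ along the path. That sum is $F(0,\dots,0)-F(\theta,\dots,\theta)$, which proves the identity.

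For Lemma \ref{lem:select}, the profile in which all types play $a^*$ is clearly an equilibrium. Let $\sigma$ be any equilibrium, and define for every $t\in\{0,\dots,m\}^n$
\[
F(t):=\sum_a\varphi(a)\prod_j\sigma_j(a_j\mid t_j).
\]
Type $k\ge1$ of agent $i$ does not gain by switching to $\sigma_i(\cdot\mid k-1)$. Therefore
\[
\sum_{t:\,t_i=k}q_m(t)\big[F(D_it)-F(t)\big]\le0 .
\]
Summing over $k$ and $i$ and applying (\ref{eq:flow}) gives
\[
\frac1m\sum_{k=1}^mF(k,\dots,k)\ge F(0,\dots,0)=\varphi(a^*).
\]
Each term on the left is at most $\varphi(a^*)$, so each equals $\varphi(a^*)$. Since $a^*$ is the unique maximizer, $\sigma_j(a_j^*\mid k)=1$ for all $j$ and $k$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

\emph{Step 1: the countdown scheme.} Let $b_i>b_i^*$ for all $i$, and set $\varphi(J):=P(J)-\sum_{i\in J}c_i/b_i$. For nonempty $S$,
\[
\varphi(N)-\varphi(N\setminus S)=L(S)-\sum_{i\in S}\frac{c_i}{b_i}>L(S)-\sum_{i\in S}x_i^*\ge0 .
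\]
Thus $N$ uniquely maximizes $\varphi$. Work is strictly dominant for types zero. For any other type of agent $i$, the payoff divided by $b_i$ differs from $\varphi$ by a term that does not depend on his action. By Lemma \ref{lem:select}, the scheme uniquely implements work. Lemma \ref{lem:flow} bounds its cost, which proves (i). Letting $b\to b^*$ and $m\to\infty$ gives $W^*\le\sum_ib_i^*$, and Proposition \ref{prop:aux} gives the reverse inequality.

\emph{Step 2: convergence of bonuses.} Take an optimal sequence, and let $h_i:=1/\E[1/B_i]$ for each scheme in it. By Proposition \ref{prop:aux}, the vector $(c_i/h_i)_i$ is feasible in (\ref{eq:aux}) and $h_i\le\E[B_i]$. Hence
\[
W^*\le\sum_ih_i\le\sum_i\E[B_i]\to W^* .
\]
It follows that $\E[B_i]-h_i\to0$ for each $i$, and that $(c_i/h_i)_i$ is a minimizing sequence for (\ref{eq:aux}). That problem has compact sublevel sets and a unique solution, so $h_i\to b_i^*$. Finally, $\E[(B_i-h_i)^2/B_i]=\E[B_i]-h_i$, and the Cauchy--Schwarz inequality yields
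\[
\big(\E|B_i-h_i|\big)^2\le\E[B_i]\big(\E[B_i]-h_i\big)\to0 .
\]
This proves (ii). \qed

\subsection{Proof of Proposition \ref{prop:free} and Proposition \ref{prop:identical}}

Every feasible $x$ in (\ref{eq:aux}) has $x_i\le L_i$, and the objective is strictly decreasing. Its value therefore equals $W^P$ if and only if $(L_i)_i$ is feasible. This is Proposition \ref{prop:free}.

With identical agents, the unique solution of (\ref{eq:aux}) is symmetric. The common threshold is then the largest $x$ with $(n-k)x\le p(n)-p(k)$ for all $k<n$, which gives the first formula.

Suppose that the technology is S-shaped, and let $x:=\min\{d_n,(p(n)-p(0))/n\}$. The constraints for $k=n-1$ and $k=0$ rule out larger thresholds. The set $\{j:d_j\ge x\}$ is an interval $\{h,\dots,n\}$. For $k\ge h-1$, every term of $\sum_{j>k}(d_j-x)$ is nonnegative. For $k<h-1$, this sum is at least $\sum_{j=1}^n(d_j-x)\ge0$, because the added terms are negative. So $x$ is feasible.

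For deterministic bonuses we use a finite-agent version of the argument of Gan and Li (2025) that all bad candidate equilibria must fail in the same direction. Label the agents so that $b_1\ge\dots\ge b_n$. Suppose that $b_kd_k\le c$ for some $k$, and take the least such $k$. Then $b_id_{k-1}>c$ for $i<k$ and $b_id_k\le c$ for $i\ge k$, so it is an equilibrium for exactly the first $k-1$ agents to work. Unique implementation thus requires $b_k\ge b_j>c/d_j$ for all $j\ge k$. Conversely, if $b_k>c/\min_{j\ge k}d_j$ for every $k$, then agent $k$ strictly prefers to work whenever the agents ahead of him do. \qed

\subsection{Proof of Proposition \ref{prop:gap}}

\emph{Step 1: the upper bound.} Choose a pair $\{i,j\}$ uniformly at random and place it at the end of the ordering. Let $g:=\max\{0,L_i+L_j-L(\{i,j\})\}$. Then $\delta_i(\Gamma_i)$ equals $L_i$ if $i$ is last and $L_i-g$ if $i$ is next to last, and likewise for $j$. By (\ref{eq:CC}), the numbers $L_i-x_i^*$ and $L_j-x_j^*$ are nonnegative and sum to at least $g$. So there is $\alpha\in[0,1]$ with $\alpha g\le L_i-x_i^*$ and $(1-\alpha)g\le L_j-x_j^*$. Place $i$ next to last with probability $\alpha$.

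Each agent $i$ belongs to the chosen pair with probability $2/n$, and conditional on this his expected secured contribution is at least $x_i^*$. Hence $\E_\rho[\delta_i(\Gamma_i)]\ge2x_i^*/n$, and Proposition \ref{prop:bench} gives $W^R\le\frac n2W^*$.

In the remaining steps $c_i=1$, and we do not normalize $P$ to lie in $[0,1]$. Rescaling $P$ leaves all cost ratios unchanged.

\emph{Step 2: tightness.} Take identical agents with $d_{n-1}=\varepsilon<1$ and $d_k=1$ otherwise. Proposition \ref{prop:identical} gives $W^*=2n/(1+\varepsilon)$. In every ordering, $\sum_i\delta_i(\Gamma_i)=1+(n-1)\varepsilon$. Proposition \ref{prop:bench} and the Cauchy--Schwarz inequality give $W^R\ge n^2/(1+(n-1)\varepsilon)$. Let $\varepsilon\to0$.

\emph{Step 3: dominance solvability.} Let $n=\ell^2$, and identify the agents with the cells of an $\ell\times\ell$ grid. Call rows and columns \emph{lines}. Let $u(S)$ count the lines that meet $S$, and let $v(S)$ count the unordered pairs in $S$ that share no line. Define
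\[
L(S):=u(S)+n\,v(S)+\varepsilon|S|,\qquad P(J):=L(N)-L(N\setminus J).
\]
Then $P$ is strictly increasing and has loss function $L$. If $v(S)=0$, then $S$ lies in one line and $u(S)\ge|S|$. Otherwise $L(S)\ge n$. Thus $x=(1,\dots,1)$ satisfies (\ref{eq:CC}), and $W^*\le n$.

Let $K_i$ be the set of agents who share no line with $i$. For $i\notin J$, let $u_i(J)$ count the lines through $i$ whose other members all belong to $J$. Then $\Delta_i(J)=u_i(J)+n|K_i\setminus J|+\varepsilon$, and so
\begin{equation}\label{eq:grid}
\delta_i(J)=u_i(J)+\varepsilon=\Delta_i(J\cup K_i).
\end{equation}
In any ordering each line has exactly one last member, so $\sum_i\delta_i(\Gamma_i)=2\ell+\varepsilon n$. As in Step 2, $W^R\ge n^2/(2\ell+\varepsilon n)$.

It remains to show that $W^D=W^R$ for this technology. Take a scheme in which only ``always work'' survives iterated deletion. That profile is then an equilibrium. Let $\sigma$ be the profile in which exactly the types in $\bigcup_rZ^r$ work. By (\ref{eq:secured}) and (\ref{eq:grid}), $\sigma_i$ is a best reply when the agents in $K_i$ always work and the others follow $\sigma$. Hence each strategy in the sets $\{\sigma_i,\text{always work}\}$ is a best reply to a profile drawn from these sets, and none of them is ever deleted. So $\sigma_i$ is ``always work'' for every $i$, and the scheme is a ranking scheme. Therefore $W^D/W^*\ge n/(2\ell+\varepsilon n)$, which tends to $\sqrt n/2$ as $\varepsilon\to0$. \qed

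\subsection{Proof of Theorem \ref{thm:many}}

Steps 1 and 2 prove necessity and the lower bound. Steps 3 and 4 construct the schemes. Given a scheme, consider pure profiles in which each type with a zero bonus plays his cheapest action, and set
\[
\Psi(\sigma):=\E\Big[P(\sigma(t))-\sum_{i:\,B_i(t_i)>0}\frac{c_i(\sigma_i(t_i))}{B_i(t_i)}\Big].
\]
As in the proof of Proposition \ref{prop:aux}, a maximizer of $\Psi$ is an equilibrium. The same holds in the game restricted to the action sets $A_i^\infty$.

\emph{Step 1: reachability is necessary.} Fix a belief on $\prod_{j\ne i}A_j^\infty$. The payoffs of agent $i$'s actions are affine in the bonus and have distinct intercepts. His best reply is thus unique at all but finitely many bonuses, and whenever it is unique it lies in $A_i^\infty$. By continuity, $A_i^\infty$ contains a best reply at every bonus. An equilibrium of the restricted game is therefore an equilibrium of the full game. If $a^*$ is not reachable, every scheme has an equilibrium in which $a^*$ is never played.

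\emph{Step 2: the lower bound.} Take a scheme in which every equilibrium plays $a^*$ with probability at least $1-\varepsilon>0$. Let $\sigma$ maximize $\Psi$, let $G$ be the event $\sigma(t)=a^*$, and for $i\in I$ let $H_i\supseteq G$ be the event $\sigma_i(t_i)=a_i^*$. On $H_i$, agent $i$ weakly prefers $a_i^*$ to $a_i^0$, so $B_i\ge\gamma_i:=c_i(a_i^*)-c_i(a_i^0)>0$. Hence $y_i:=\E[\one_{H_i}/B_i]$ lies in $(0,1/\gamma_i]$.

Fix $a$ as in (\ref{eq:CCmany}), and change $\sigma$ so that each $i\in I$ plays $a_i$ on $H_i$. On $G$ the profile becomes $a$. The expected success probability thus changes by at least $P(a)-P(a^*)-2\varepsilon$. Since $\Psi$ cannot increase,
\[
\sum_{i\in I}y_i\big[c_i(a_i^*)-c_i(a_i)\big]\le P(a^*)-P(a)+2\varepsilon .
\]
By the Cauchy--Schwarz inequality, the expected payment under $\sigma$, divided by $P(a^*)$, is at least
\[
\sum_{i\in I}\E[\one_GB_i]\ge\sum_{i\in I}\frac{\Pr(G)^2}{\E[\one_G/B_i]}\ge(1-\varepsilon)^2\sum_{i\in I}\frac1{y_i}.
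\]
Now take an implementing sequence of finite cost, and pass to a subsequence attaining the limit inferior. Along it, $\varepsilon\to0$ and the vectors $y$ are eventually bounded away from zero. Any limit point $y$ lies in $Y$, and the cost is at least $\sum_{i\in I}1/y_i$. The minimum of this sum over a nonempty $Y$ is attained, because (\ref{eq:CCmany}) implies $y_i\le1/\gamma_i$ and the sum diverges as any $y_i\to0$.

\emph{Step 3: construction.} Suppose that $a^*$ is reachable, and fix $y\in Y$. The \emph{level} of $r\in A_i^\infty$ is the least $k$ with $r\in A_i^k$. At level zero, set $\beta_{ir}=0$. At level $k\ge1$, fix a bonus $\beta_{ir}$ and a belief $\mu_{ir}$ on $\prod_{j\ne i}A_j^{k-1}$ for which $r$ is the unique best reply. Here $\beta_{ir}>0$, since $r\ne a_i^0$. There are finitely many pairs $(i,r)$. So there is $\kappa\in(0,1)$ such that each such $r$ remains the unique best reply at $\beta_{ir}$ to every belief $(1-\kappa')\mu_{ir}+\kappa'\nu$, where $\kappa'\le\kappa$ and $\nu$ is any belief on $\prod_{j\ne i}A_j$. For $i\in I$, write $(\beta_i,\mu_i)$ for the pair attached to $a_i^*$.

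Let $M:=\sum_i|A_i^\infty|$, and let $K$ be the highest level. Fix $m\ge1$ and $\eta>0$, and define
\[
\omega:=\sqrt{\frac{2n}{m+1}}+n\eta,\qquad
w_k:=\omega\Big(\frac{M+1}{\kappa}\Big)^{K+1-k}\quad(k=1,\dots,K+1).
\]
Agent $i$ has \emph{counter} types $1,\dots,m$ and one \emph{anchor} type for each $r\in A_i^\infty$. The counter value zero is identified with the anchor $a_i^*$. The prior is the normalized sum of the following blocks.
\begin{enumerate}
\item[(a)] The countdown prior $q_m$, with mass one.
\item[(b)] For each $i\in I$ and $k\in\{1,\dots,m\}$, a block of mass $\eta\,q_m(t_i=k)$ in which $i$ has counter $k$ and the others have anchors drawn from $\mu_i$.
\item[(c)] For each $i$ and each anchor $r$ of level $k\ge1$, a block of mass $w_k$ in which $i$ has anchor $r$ and the others have anchors drawn from $\mu_{ir}$.
\end{enumerate}
Types of probability zero are dropped. Anchor $r$ of agent $i$ receives the bonus $\beta_{ir}$. The counter types of $i\in I$ receive $(1+\eta)/(y_i+\eta/\beta_i)$, and those of $j\notin I$ receive zero.

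\emph{Step 4: equilibrium.} We claim that in every equilibrium each anchor $r$ plays $r$. At level zero this holds because the bonus is zero. Consider an anchor of level $k\ge1$, and suppose that the claim holds at lower levels. In its own block, which has mass $w_k$, the others' actions are distributed as $\mu_{ir}$. The anchor has mass at most $\omega$ in (a) and (b) together. The only other blocks of (c) in which it appears have level above $k$. Its total mass outside its own block is thus at most
\[
\omega+Mw_{k+1}\le(M+1)w_{k+1}=\kappa w_k .
\]
By the choice of $\kappa$, it plays $r$. This proves the claim.

The counter types of $j\notin I$ play $a_j^0=a_j^*$. For $i\in I$, define
\[
f_i(a_i):=\E_{\mu_i}[P(a_i,a_{-i})]-c_i(a_i)/\beta_i ,
\]
which $a_i^*$ uniquely maximizes. Counter $k$ of agent $i$ appears only in (a) and in its own block of (b), with masses in the ratio $1:\eta$. His interim payoff from $a_i$, multiplied by $1+\eta$ and divided by his bonus, is therefore
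\[
\E_{q_m}[P(a_i,a_{-i})\mid t_i=k]-y_ic_i(a_i)+\eta f_i(a_i).
\]
So he maximizes the expectation under $q_m$ of
\[
\varphi(a):=P(a)-\sum_{j\in I}y_jc_j(a_j)+\eta\sum_{j\in I}f_j(a_j).
\]
Restrict each $j\notin I$ to the single action $a_j^0$. By (\ref{eq:CCmany}), $a^*$ maximizes the first two terms of $\varphi$ together, and it uniquely maximizes the third. Lemma \ref{lem:select} implies that every counter type plays his target action. An equilibrium exists because the game is finite, so it is unique, and it plays $a^*$ throughout block (a).

Finally, let $m\to\infty$ and $\eta\to0$. The blocks (b) and (c) have total mass at most $n\eta+Mw_1\to0$, all bonuses stay bounded, and counter value zero has vanishing probability. The sequence therefore implements $a^*$ at cost $\sum_{i\in I}1/y_i$. \qed

\subsection{Proof of Proposition \ref{prop:segal} and Proposition \ref{prop:corr}}

In the participation model, every maximizer of $\E[V(J_\sigma(t))-\sum_{i\in J_\sigma(t)}\pi_i(t_i)]$ is an equilibrium. If full participation is the only equilibrium, comparing it with the profile in which exactly $S$ always abstains shows that expected prices satisfy the stated constraints. Conversely, let $\pi$ satisfy them and let $\varepsilon>0$. Then $N$ uniquely maximizes $V(J)-\sum_{i\in J}(\pi_i-\varepsilon)$. Draw types from $q_m$. Charge positive types $\pi_i-\varepsilon$, and charge types zero a fixed price at which participation is strictly dominant. By Lemma \ref{lem:select}, full participation is the unique equilibrium. By Lemma \ref{lem:flow}, revenue tends to $\sum_i\pi_i-n\varepsilon$ as $m\to\infty$. This proves Proposition \ref{prop:segal}.

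For Proposition \ref{prop:corr}, let $z=(z_i)_i$ be the signals, and take an equilibrium $\sigma$. With $\varphi$ as in the proof of Theorem \ref{thm:main}, define
\[
F(t):=\E_z\Big[\sum_a\varphi(a)\prod_j\sigma_j(a_j\mid t_j,z_j)\Big].
\]
Agent $i$ can play $\sigma_i(\cdot\mid t_i-1,z_i)$ whenever $t_i\ge1$. Because $z$ is independent of $t$, his gain from doing so is $b_i\sum_tq_m(t)[F(D_it)-F(t)]$, which must be nonpositive. Types zero work after every signal. As in the proof of Lemma \ref{lem:select}, $F(k,\dots,k)=\varphi(N)$ for every $k$, so all agents work with probability one.

For the last claim, suppose that a sequence of bonus functions converges to the original one and that each has an equilibrium in which some type shirks with positive probability. Along a subsequence these equilibria converge to an equilibrium of the original scheme, hence to the profile in which all types work. Work is a strict best reply to that profile for every type. It is therefore a strict best reply late in the subsequence as well, a contradiction. \qed

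\end{document}
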